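\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}

\title{\bf Universal Eigenvalue-Gap Statistics for Arbitrary Matrices\\ under Independent Entrywise Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the eigenvalue gaps of a real symmetric $n\times n$ matrix whose entries have been perturbed independently. We prove that, at all but a vanishing fraction of the indices, ratios of consecutive gaps follow the law of the Gaussian Orthogonal Ensemble (GOE) as soon as the noise variance, truncated at unit scale, exceeds the mean eigenvalue spacing by a polylogarithmic factor. The unperturbed matrix is arbitrary, and the noise may be discrete, sparse, heavy-tailed, and different from entry to entry. For noise of size $\sigma$ added to a matrix $M$, the condition is $\sigma\ge \mathrm{polylog}(n)\,\|M\|/n$, which is optimal up to the logarithms. For any graph of average degree $d$, it suffices to flip $\sqrt{d+1}\,\mathrm{polylog}(n)$ random pairs per vertex. The proof never identifies a density of states. It turns the monotonicity of gaps under Dyson Brownian motion into an $\ell^1$ contraction with an explicit dissipation term.
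\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a real symmetric $n\times n$ matrix, and let $H$ be obtained by adding independent noise to each entry on or above the diagonal. How are the gaps between consecutive eigenvalues of $H$ distributed? When $M=0$, this is the Wigner--Dyson--Mehta universality problem \cite{Mehta}. It also arises whenever noise is added on purpose, as in the private release of covariance matrices \cite{DTTZ} and in smoothed analysis. There $M$ is the input, so nothing can be assumed about it, and the noise is often weak or discrete.

For arbitrary $M$, most earlier work gives lower bounds on the gaps. Mangoubi and Vishnoi \cite{MV23,MV25} showed that the gaps of $M$ plus Gaussian noise dominate those of the noise alone. They deduced tail bounds with the optimal exponent and used them to analyze private low-rank approximation. For discrete noise, \cite{NTV,LVY} give tail bounds that depend on $\|M\|$. These results do not determine the law of the gaps.

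The law is known for structured models. It is that of the GOE for Wigner matrices \cite{ESY11,TV,EY,BEYY}, including heavy-tailed ones \cite{Agg,ALY}, for Erd\H os--R\'enyi graphs of polynomial degree \cite{HLY}, and for deformations no larger than the noise, under moment assumptions \cite{LSSY,AEK}. Weaker noise is covered by \cite{LY,LSY} and, in the complex case, by \cite{CNV}, provided that the noise is Gaussian and the spectrum of $M$ is regular. Recent work treats random regular graphs \cite{BH,HHW,OAI} and Rosenzweig--Porter-type models \cite{CEH}. To our knowledge, no earlier theorem determines the law of the gaps for an arbitrary matrix under weak non-Gaussian noise or under sparse noise.

\paragraph{Our contributions.}
We prove one criterion for GOE gap statistics that needs no structure beyond independence (Theorem \ref{thm:main}). Suppose that every off-diagonal entry is concentrated on an interval of length $1$ and has variance at least $p$ there. Then GOE statistics hold once the mean eigenvalue spacing is below $p/\mathrm{polylog}(n)$. Up to the logarithms, this is Anderson's resonance count \cite{And}: each site should be coupled to many sites whose energy is within the coupling strength of its own. We deduce universality for arbitrary matrices under arbitrary nondegenerate noise with $1+\eps$ moments (Theorem \ref{thm:noise}) and for arbitrary graphs under sparse random flips (Theorem \ref{thm:graph}).

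Our conclusion concerns all but $o(n)$ indices. Several of the works above reach every bulk index or a fixed energy in their own settings, and we do not prove that here.

\section{Main results}

Write $\lambda_1\ge\dots\ge\lambda_n$ for the eigenvalues of $H$ and $u_i=\lambda_i-\lambda_{i+1}$ for its gaps. Since no density of states is available, we use scale-invariant statistics. A \emph{test function} is a map $f:(0,\infty)^k\to[0,1]$ such that $f(cu)=f(u)$ for all $c>0$ and $x\mapsto f(e^{x_1},\dots,e^{x_k})$ is smooth with bounded derivatives up to order three. For $i\le n-k$ put $f_i=f(u_i,\dots,u_{i+k-1})$, with $f_i=0$ if one of these gaps vanishes.

Let $\xi=(\xi_1,\dots,\xi_n)$ be the gaps of the circular orthogonal ensemble, scaled to have mean one (Section \ref{sec:circ}), and put $\mu_n(f)=\E f(\xi_1,\dots,\xi_k)$. As $n\to\infty$, this tends to the corresponding value in the bulk of the GOE \cite{Mehta}. A sequence of random matrices \emph{has GOE gap statistics} if, for every test function,
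\[
\sup_{s\in[-1,1]^{n-k}}\E\Big|\frac1n\sum_{i=1}^{n-k}s_i\big(f_i-\mu_n(f)\big)\Big|\longrightarrow0 .
\]
Taking $s_i=1$ shows that the empirical law of the gap ratios converges in probability. Taking $s_i$ to be the sign of $\E f_i-\mu_n(f)$ shows that $\E f_i-\mu_n(f)\to0$ for all but $o(n)$ individual indices.

\subsection{Noisy matrices and noisy graphs}

In the next two theorems, $C_1$ is an absolute constant.

\begin{theorem}[Arbitrary matrix, independent noise]\label{thm:noise}
Fix $q\in(1,2]$ and $K\ge1$. Let $W$ be real symmetric with independent entries on and above the diagonal, such that
\[
\E|W_{ab}|^q\le K\quad(a\le b),\qquad \sup_{x\in\R}\PP\big(|W_{ab}-x|\le 1/K\big)\le1-1/K\quad(a<b).
\]
Let $\sigma=\sigma_n>0$. Let $M$ be any real symmetric matrix with all but $o(n)$ of its eigenvalues in an interval of length $\sigma n/(\log n)^{C_1}$. Then $M+\sigma W$ has GOE gap statistics.
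\end{theorem}

This covers the real Gaussian mechanism, the Laplace mechanism, and their discrete versions. The conclusion can fail when $\sigma$ is a small constant times $\|M\|/n$; see Section \ref{sec:cor}.

\begin{theorem}[Graphs with independent edges]\label{thm:graph}
Consider a random graph on $n$ vertices with independent edges, arbitrary edge probabilities in $[p,1-p]$, and expected average degree $\bar d$. If $np\ge\sqrt{\bar d}\,(\log n)^{C_1}$ and $p>0$, then its adjacency matrix has GOE gap statistics.
\end{theorem}

If each pair in a fixed graph of average degree $d$ is flipped with probability $p\le1/2$, then $\bar d\le d+np$. So $np\ge\sqrt{d+1}\,\mathrm{polylog}(n)$ suffices. In particular, $\eps$-private randomized response produces GOE gap statistics from every input graph whenever $\eps\le\frac12\log n-C\log\log n$, for an absolute constant $C$.

\subsection{The general criterion}

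\begin{assumption}[$(p,\Lambda)$ noise]\label{ass}
$H$ is real symmetric, and its entries $H_{ab}$, $a\le b$, are independent. For each $a<b$ there is an interval $I_{ab}$ of length $1$ with
\[
\PP(H_{ab}\notin I_{ab})\le1/\Lambda,\qquad \Var(H_{ab}\mid H_{ab}\in I_{ab})\ge p .
\]
\end{assumption}

The positions of the intervals, the laws outside them, and the laws of the diagonal entries are unrestricted.

\begin{theorem}[Universality from independence]\label{thm:main}
There are absolute constants $C_0,c_0>0$ with the following property. Let $H$ satisfy Assumption \ref{ass} with $\Lambda\ge(\log n)^{C_0}$ and $np\ge\Lambda^2$. Let $\varphi:\R\to[0,1]$ be $1$-Lipschitz and supported in an interval of length $np/\Lambda$. Then, for every test function $f$ and all deterministic $s_i\in[-1,1]$,
\[
\E\Big|\frac1n\sum_{i=1}^{n-k}s_i\,\varphi(\lambda_i)\big(f_i-\mu_n(f)\big)\Big|\le C_f\,\Lambda^{-c_0},
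\]
where $C_f$ depends only on $f$.
\end{theorem}

\subsection{Coupling of eigenvalue gaps}

Let $G$ be a GOE matrix with variance $1$ off the diagonal and $2$ on it. For gap vectors $u,v$ and an interval of indices $B\subset\{1,\dots,n-1\}$, write
\[
U_B=\sum_{i\in B}u_i,\qquad V_B=\sum_{i\in B}v_i,\qquad W_B^+=\sum_{i\in B}(u_i-v_i)_+,\qquad W_B^-=\sum_{i\in B}(v_i-u_i)_+ .
\]
The next lemma says that, under a suitable coupling, $W_B^+$ and $W_B^-$ are rarely both large.

\begin{lemma}[Gap coupling]\label{lem:couple}
Let $M$ be any real symmetric matrix, let $y,c>0$, and let $u$ be the gap vector of $M+yG$. There is a coupling of $u$ with $v=c\,\xi$ such that, for every family of disjoint intervals $B$,
\[
\E\sum_B\frac{W_B^+\,W_B^-}{V_B^2\,(V_B+W_B^+)}\le\frac{nc}{y^2}.
\]
\end{lemma}

\section{Preliminaries}

\subsection{The circular ensemble}\label{sec:circ}

For $n\ge3$, the vector $\xi$ lies in the simplex $\{\xi_j>0,\ \sum_j\xi_j=n\}$, with density proportional to
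\[
\prod_{1\le i<j\le n}\sin\big(\pi(\xi_i+\dots+\xi_{j-1})/n\big).
\]
Its law is invariant under cyclic shifts, so $\E\xi_j=1$.

\begin{lemma}\label{lem:circ}
We have $\E\xi_j^2\le2$ and $\PP(\xi_j\le x)\le x$. For every locally Lipschitz $g$ on $(0,\infty)^n$ with $\E g(\xi)^2<\infty$,
\[
\Var g(\xi)\le\E\sum_j\xi_j^2\,(\partial_jg(\xi))^2 .
\]
\end{lemma}

\begin{proof}
Each factor of the density is log-concave. The factors for cyclically adjacent points are $\sin(\pi\xi_j/n)$, $1\le j\le n$, and $-\log\sin(\pi x/n)$ has second derivative at least $x^{-2}$. So the Hessian of the negative log-density dominates $h\mapsto\sum_jh_j^2/\xi_j^2$ along the simplex. The variance bound is now the Brascamp--Lieb inequality \cite{BL}. By Pr\'ekopa's theorem, $\xi_j$ is log-concave on $[0,\infty)$ with mean one. The first two bounds are the standard comparisons of such a variable with an exponential one \cite{BP}.
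\end{proof}

\subsection{Resolvents}

Let $R(z)=(H-z)^{-1}$, and let $\psi_1,\dots,\psi_n$ be orthonormal eigenvectors of $H$. For $E\in\R$ and $y>0$ define
\begin{gather*}
N_E(y)=y\im\tr R(E+\ii y)=\sum_j\frac{y^2}{(\lambda_j-E)^2+y^2},\\
\gamma_a(E,y)=\sum_{j\ge0}\im R_{aa}(E+\ii2^jy),\qquad
\Gamma_E(y)=y\sum_a\gamma_a(E,y)=\sum_{j\ge0}2^{-j}N_E(2^jy).
\end{gather*}
The following facts come from the spectral decomposition and, for (R4), from interlacing.
\begin{itemize}
\item[(R1)] $N_E(y)$ is nondecreasing in $y$, $N_E(2y)\le4N_E(y)$, and $\int N_E(y)\,dE=\pi ny$. Also $\im R_{aa}(E+\ii y)\le2\im R_{aa}(E+2\ii y)$.
\item[(R2)] The logarithms of $N_E(y)$, $\gamma_a(E,y)$ and $\Gamma_E(y)$ are $(1/y)$-Lipschitz in $E$.
\item[(R3)] $\gamma_a(E,y)\le2/y$, and $\sum_j\psi_j(a)^2/(|\lambda_j-E|+y)\le4\gamma_a(E,y)$.
\item[(R4)] Changing $H_{ab}=H_{ba}$ changes $N_E(y)$ by at most $4$ and $\Gamma_E(y)$ by at most $8$.
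\item[(R5)] For $T>0$, the $2y$-neighbourhood of $\{E:N_E(y)\ge T/2\}$ has measure $O(ny/T)$. The set itself is covered by $O(n/T)$ intervals of length $y$ that meet it. Both statements follow from (R1) and (R2).
\end{itemize}

\subsection{Characteristic functions}

Let $\nu^0$ be a law on an interval of length $1$ with variance at least $p$, and let $Y,Y'$ be independent samples from it. For $|x|\le1$ we have $|\E e^{\ii xY}|^2=\E\cos x(Y-Y')\le1-2px^2/3$. Hence any random variable $\hat Y$ whose law dominates the measure $\frac14\nu^0$ satisfies
\begin{equation}\label{eq:char}
|\E e^{\ii x\hat Y}|\le e^{-px^2/12}\qquad(|x|\le1).
\end{equation}
This applies to the off-diagonal entries in Assumption \ref{ass} when $\Lambda\ge2$. The bound is preserved by adding an independent variable.

\section{Overview of the proof of Theorem \ref{thm:main}}

The usual route to universality has three steps \cite{ESY11,TV}. One proves a local law, runs Dyson Brownian motion \cite{Dyson} for a short time, and removes the Gaussian component by matching moments. The local law feeds both later steps. In our setting the spectrum may contain clusters at many different scales, and we have no deterministic approximation to it. So we carry out the last two steps without one.

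\subsection{Gaussian noise: from monotonicity to contraction}

Under Dyson Brownian motion, enlarging one gap increases the drift of every other gap. Tsai \cite{Tsai} used this to construct the infinite system, and it underlies the comparison lemma of \cite{MV23}: gap vectors that start ordered stay ordered. We apply it to vectors that are \emph{not} ordered. Drive the Langevin dynamics for the spectrum of $M+yG$ and for the circular ensemble with the same Brownian motions, as in the coupling of \cite{BEYY}. Then discrepancies of opposite sign annihilate, as they do in Liggett's coupling of exclusion processes \cite{Lig}.

The matrix $M$ enters only through the gradient of a convex symmetric function. That force pushes eigenvalues apart, so it has a favourable sign, and the annihilation rate is bounded uniformly in $M$. This is Lemma \ref{lem:couple}. On a block where $U_B$ slightly exceeds $V_B$, the lemma forces $W_B^-$ to be small, and hence $u\approx v$.

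\subsection{Removing the Gaussian component}

We sort energies by the scale $y$ at which they see about $T$ eigenvalues, where $T$ is a small power of $\Lambda$. For each $y$ we move variance $y^2$ from every entry into a Gaussian. This leaves the gap statistics at that scale almost unchanged, provided that a single entry has little effect on the resolvent.

That proviso is a weak form of delocalization. We prove it by a Schur complement induction over scales, in the spirit of \cite{ESY09}. The induction needs only a \emph{lower} bound on the number of eigenvalues near $E$, which holds at most eigenvalues by counting. The comparison interpolates all the entry laws at once, as in \cite{KY}, and smooths the gaps through the counting function, as in \cite{LLM}.

\section{Noisy matrices and graphs: Proof of Theorems \ref{thm:noise} and \ref{thm:graph}}\label{sec:cor}

Take $C_1=3C_0$ and $\Lambda=(\log n)^{C_0}$, with $n$ large. We use Theorem \ref{thm:main} with $\varphi=1$ on the middle half of an interval of the allowed length. It then suffices to show that the expected number of eigenvalues outside this middle half is $o(n)$.

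\begin{proof}[Proof of Theorem \ref{thm:noise}]
Let $A=K\Lambda$ and $H=(M+\sigma W)/(2A\sigma)$. By Markov's inequality, $\PP(|W_{ab}|>A)\le1/\Lambda$. Given $|W_{ab}|\le A$, an off-diagonal entry is more than $1/K$ from its conditional mean with probability at least $1/(2K)$. So Assumption \ref{ass} holds with $p=1/(8K^5\Lambda^2)$, and $np\ge\Lambda^2$. In the original units the allowed length is $\sigma n/(4K^4\Lambda^2)$.

By concavity, $\tr|W|^q\le\sum_a((W^2)_{aa})^{q/2}\le\sum_{a,b}|W_{ab}|^q$. Hence the expected number of eigenvalues of $W$ larger than $n/\Lambda^3$ in modulus is at most $Kn^2(\Lambda^3/n)^q=o(n)$. By Weyl's inequalities, in expectation all but $o(n)$ eigenvalues of $M+\sigma W$ lie in a fixed interval of length $3\sigma n/\Lambda^3$. This is less than half the allowed length.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
Assumption \ref{ass} holds with $I_{ab}=[0,1]$ and variance $p/2$. Since $\bar d\ge np/2$, the hypothesis gives $np\ge\Lambda^6/2$. Centre the interval at $0$. Its middle half has radius $r=np/(8\Lambda)\ge\sqrt{\bar d}\,\Lambda^2/8$. Since $\E\tr H^2=n\bar d$, the expected number of eigenvalues outside it is at most $n\bar d/r^2=o(n)$.
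\end{proof}

\paragraph{Optimality of the threshold.}
Let $x(t)$ be the spectrum of $M+\sqrt t\,G$ for $M=\mathrm{diag}(n,n-1,\dots,1)$. It has the marginals of the process $dx=\sqrt2\,d\mathsf B+h(x)\,dt$, where $h_i(x)=\sum_{j\ne i}(x_i-x_j)^{-1}$. The field $h$ is the gradient of a concave function, so
\[
\tfrac{d}{dt}\E|x(t)-x(0)|^2\le2n+2\,\E\langle x(t)-x(0),h(x(0))\rangle .
\]
Since $|h(x(0))|^2=O(n)$, Gronwall's inequality gives $\E|x(\sigma^2)-x(0)|^2=O(n\sigma^2)$ for $\sigma\le1$. When $\sigma$ is a small constant, most gap ratios are therefore close to $1$, and the statistics are not those of the GOE. Here $\|M\|/n=1$.

\section{Universality from independence: Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Decomposition into scales}

Let $D$ be a large absolute constant, fixed at the end of Section \ref{sec:comp}. Put $T=\Lambda^{1/D}$ and $C_0=80D$, so that $\log n\le T^{1/80}$. From now on $C$ denotes constants depending only on $f$, and $\mu=\mu_n(f)$. We may assume $T\ge C$, since otherwise the theorem is trivial. As $p\le1/4$, we have $\Lambda\le\sqrt n$. Let $J$ be an interval of length $np/\Lambda\in[\Lambda,n]$ that contains the support of $\varphi$.

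For $l\in\mathbb Z$ set
\[
y_l=2^{-l}\,T^2p/\Lambda,\qquad T_l=T\max(1,2^{-l}).
\]
Choose $m_-<0<m_+$ with $y_{m_-}\in[\Lambda^{1/4},2\Lambda^{1/4})$ and $y_{m_+}\in[n^{-2},2n^{-2})$. Then $m_+-m_-\le C\log n$ and $y_0\le1/T$.

Fix a smooth nondecreasing $\vartheta$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Put $\alpha_l(E)=\vartheta(N_E(y_l)/T_l)$. For $0\le m<m_+$ define
\[
\chi_m(E)=\varphi(E)\Big(\prod_{m_-\le l<0}\alpha_l(E)\Big)\big(\alpha_m(E)-\alpha_{m+1}(E)\big)\Big(1-\vartheta\big(\Gamma_E(y_m)/T^2\big)\Big).
\]
By (R1) and (R2), $\chi_m\ge0$, $\sum_m\chi_m\le\varphi$, and $\chi_m$ is $(C/y_m)$-Lipschitz. On its support,
\begin{equation}\label{eq:supp}
E\in J,\qquad N_E(y_l)\ge T_l\ \ (m_-\le l\le m),\qquad N_E(y_m)\le8T,\qquad\Gamma_E(y_m)\le2T^2 .
\end{equation}

We also cut off gaps that are too small or too large for the scale $y_m$. Let
\[
\zeta_m(u_1,\dots,u_k)=\prod_{j=1}^k\vartheta(4T^3u_j/y_m)\big(1-\vartheta(4ku_j/y_m)\big).
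\]
It equals $1$ when all $u_j/y_m\in[\frac12T^{-3},\frac1{4k}]$, and it vanishes unless all $u_j/y_m\in[\frac14T^{-3},\frac1{2k}]$. Define
\[
w_{m,i}=\zeta_m(u_i,\dots,u_{i+k-1})\,\frac1{u_i}\int_{\lambda_{i+1}}^{\lambda_i}\chi_m(E)\,dE\ \in[0,1],
\]
with $w_{m,i}=0$ if $u_i=0$ or $i>n-k$. The two quantities to be controlled are
\[
Z_m=\sum_is_i\,w_{m,i}\,(f_i-\mu),\qquad Z'_m=\sum_{i=1}^n\big(\chi_m(\lambda_i)-w_{m,i}\big).
\]
Both are deterministic functions of the matrix.

\subsection{Preliminary results}

The next three lemmas are proved in Sections \ref{sec:gauss}--\ref{sec:comp}.

\begin{lemma}[Gaussian perturbations]\label{lem:gauss}
For every real symmetric $M$ and $0\le m<m_+$,
\[
\E|Z_m(M+y_mG)|+\E|Z'_m(M+y_mG)|\le CnT^{-1/40}.
\]
\end{lemma}

\begin{lemma}[Weak delocalization]\label{lem:deloc}
Consider a real symmetric matrix with independent entries on and above the diagonal, whose off-diagonal entries satisfy \eqref{eq:char}. With probability at least $1-n^{-100}$, the following holds for all $E\in J$ and $0\le m\le m_+$. If $N_E(y_l)\ge T_l/2$ for all $m_-\le l\le m$, then $\max_a\gamma_a(E,y_m)\le\Lambda^{-1/5}$.
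\end{lemma}

\begin{lemma}[Comparison]\label{lem:comp}
For each $0\le m<m_+$ there is a random symmetric matrix $X$, independent of $G$, such that for $Z\in\{Z_m,Z_m'\}$,
\[
\E|Z(H)|\le\E|Z(X+y_mG)|+Cn/T .
\]
\end{lemma}

We also need the scales to account for almost all eigenvalues.

\begin{lemma}[Coverage]\label{lem:cover}
$\E\sum_i\big(\varphi(\lambda_i)-\sum_m\chi_m(\lambda_i)\big)\le Cn(\log n)^2/T$.
\end{lemma}

\begin{proof}
If $\sum_m\chi_m(E)\ne\varphi(E)$, then $E\in J$ and one of the following holds:
\begin{itemize}
\item[(a)] $N_E(y_l)<2T_l$ for some $m_-\le l\le0$;
\item[(b)] $N_E(y_m)\le8T$ and $\Gamma_E(y_m)>T^2$ for some $0\le m<m_+$;
\item[(c)] $N_E(y_l)\ge T_l$ for all $m_-\le l\le m_+$.
\end{itemize}
Indeed, if all three fail, then $\alpha_l=1$ for $l\le0$, $\alpha_{m_+}=0$, and the last factor of $\chi_m$ is $1$ whenever $\alpha_m\ne\alpha_{m+1}$. So the sum telescopes to $\varphi(E)$.

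For (a), cover $J$ by at most $2|J|/y_l$ consecutive intervals of length $y_l$. An interval that contains such an $E$ holds at most $4T_l$ eigenvalues. This gives at most $8|J|T_l/y_l=8n/T$ eigenvalues for each $l$.

For (b), use intervals of length $y_m$. One that contains such an $E$ holds at most $16T$ eigenvalues, and $\Gamma(y_m)\ge T^2/e$ throughout it by (R2). The integral of $\Gamma_E(y_m)$ over the cover is at most
\[
\sum_{j\ge0}2^{-j}\min(\pi n2^jy_m,\,2n|J|)\le Cny_m\log n .
\]
So there are at most $Cn\log n/T^2$ such intervals, and at most $Cn\log n/T$ eigenvalues for each $m$.

On the event of Lemma \ref{lem:deloc}, (c) would give $T\le N_E(y_{m_+})\le ny_{m_+}<1$, which is impossible. Summing over $l$ and $m$ finishes the proof.
\end{proof}

\subsection{Completing the proof}

Condition on $X$ and combine Lemmas \ref{lem:gauss} and \ref{lem:comp}. For the matrix $H$ we get
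\[
\sum_m\big(\E|Z_m|+\E|Z_m'|\big)\le CnT^{-1/40}\log n\le CnT^{-1/80}.
\]
Let $w_i=\sum_mw_{m,i}$. If $w_i\neq0$ then $u_i\le y_0$. Since $\sum_m\chi_m\le\varphi$ and $\varphi$ is $1$-Lipschitz, it follows that $w_i\le\varphi(\lambda_i)+y_0$. With Lemma \ref{lem:cover},
\[
\E\sum_i|\varphi(\lambda_i)-w_i|\le2ny_0+\E\sum_i\Big(\varphi(\lambda_i)-\sum_m\chi_m(\lambda_i)\Big)+\sum_m\E Z_m'\le CnT^{-1/80}.
\]
Finally,
\[
\Big|\sum_is_i\varphi(\lambda_i)(f_i-\mu)\Big|\le\sum_m|Z_m|+\sum_i|\varphi(\lambda_i)-w_i| .
\]
This proves Theorem \ref{thm:main} with $c_0=1/(80D)$. \qed

\section{Gap coupling: Proof of Lemma \ref{lem:couple}}

\paragraph{Step 1: Two stationary diffusions.}
On $\{x_1>\dots>x_n\}$, the spectrum of $M+yG$ has density proportional to
\[
\prod_{i<j}(x_i-x_j)\,e^{-|x|^2/(4y^2)+\phi(x)},\qquad
\phi(x)=\log\int_{O(n)}e^{\tr(MO\,\mathrm{diag}(x)O^\top)/(2y^2)}\,dO .
\]
The function $\phi$ is convex and symmetric, with bounded first and second derivatives. Convexity and symmetry give $\partial_i\phi\ge\partial_{i+1}\phi$ when $x_i>x_{i+1}$. So the force $F_i=\partial_i\phi-x_i/(2y^2)$ satisfies
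\begin{equation}\label{eq:force}
F_{i+1}(x)-F_i(x)\le(x_i-x_{i+1})/(2y^2).
\end{equation}

Put $\ell=nc$. With the same standard Brownian motions $\mathsf B_i$, consider
\[
dx_i=\sqrt2\,d\mathsf B_i+\Big(\sum_{j\ne i}\frac1{x_i-x_j}+F_i(x)\Big)dt,\qquad
dz_i=\sqrt2\,d\mathsf B_i+\sum_{j\ne i}\frac\pi\ell\cot\frac{\pi(z_i-z_j)}\ell\,dt,
\]
where $z_1>\dots>z_n>z_1-\ell$. These are Dyson Brownian motion with a Lipschitz drift and circular Dyson Brownian motion. Both have global strong solutions without collisions \cite{CL97,CL01}. They are the Langevin dynamics of the density above and of the circular ensemble. Start them from these laws. At every time, the gaps $u$ of $x$ then have the law of the gaps of $M+yG$, and the gaps $v$ of $z$ have the law of $c\,\xi$.

The function $g(r)=\frac\pi\ell\cot\frac{\pi r}\ell-\frac1r$, with $g(0)=0$, is decreasing on $(-\ell,\ell)$. The drift of $z_i$ is $\sum_{j\ne i}(z_i-z_j)^{-1}+\tilde F_i$ with $\tilde F_i=\sum_jg(z_i-z_j)$. Hence $\tilde F_i\le\tilde F_{i+1}$.

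\paragraph{Step 2: The drift of the gaps.}
For $i\ne j$, let $\Sigma_{ij}(u)$ be the sum of the gaps with index between $i$ and $j$, inclusive. The logarithmic repulsion gives the $i$th gap the drift
\[
\mathcal D_i(u)=\frac2{u_i}-\sum_{j\ne i}\frac{u_i}{\Sigma_{ij}(u)\,(\Sigma_{ij}(u)-u_i)},\qquad1\le i\le n-1 .
\]
We use two properties. First, $\mathcal D_i$ is increasing in $u_j$ for $j\ne i$. Second, the total
\[
\sum_i\mathcal D_i(u)=\sum_{j>1}\frac1{x_1-x_j}+\sum_{j<n}\frac1{x_j-x_n}
\]
is decreasing in every gap.

Let $S=\{i\le n-1:v_i>u_i\}$, and let $\bar u=\max(u,v)$ coordinatewise. The first property gives $\mathcal D_i(\bar u)\ge\mathcal D_i(u)$ for $i\notin S$. The second then gives $\sum_{i\in S}\mathcal D_i(\bar u)\le\sum_{i\in S}\mathcal D_i(u)$. Therefore
\begin{equation}\label{eq:kato}
\sum_{i\in S}\big(\mathcal D_i(v)-\mathcal D_i(u)\big)\le-\mathcal Q,\qquad
\mathcal Q:=\sum_{i\in S}\big(\mathcal D_i(\bar u)-\mathcal D_i(v)\big).
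\end{equation}

For $i\in S$ we have $\bar u_i=v_i$ and $\bar u_j=v_j+\delta_j$, where $\delta_j=(u_j-v_j)_+$. So every term $j$ in $\mathcal D_i(\bar u)-\mathcal D_i(v)$ is nonnegative. If $i,j\in B$, then $\Sigma_{ij}(v)\le V_B$, and the term is at least
\[
\frac{v_i}{\Sigma_{ij}(v)(\Sigma_{ij}(v)-v_i)}\cdot\frac{\delta_j}{\Sigma_{ij}(v)+\delta_j}\ge\frac{v_i}{V_B^2}\cdot\frac{\delta_j}{V_B+W_B^+}.
\]
Sum over $j\in B$ and over $i\in S\cap B$, and use $\sum_{i\in S\cap B}v_i\ge W_B^-$. For every family of disjoint intervals,
\begin{equation}\label{eq:diss}
\mathcal Q\ge\sum_B\frac{W_B^+W_B^-}{V_B^2(V_B+W_B^+)} .
\end{equation}

\paragraph{Step 3: Integrating in time.}
The noise cancels in $v-u$, so $\sum_{i<n}(v_i-u_i)_+$ is locally Lipschitz in time. It lies in $[0,nc]$. By \eqref{eq:force}, \eqref{eq:kato} and $\tilde F_i\le\tilde F_{i+1}$, its derivative is almost everywhere at most
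\[
-\mathcal Q+\sum_{i\in S}\frac{u_i}{2y^2}\le-\mathcal Q+\frac{nc}{2y^2}.
\]
Hence $\int_0^{2y^2}\mathcal Q\,dt\le2nc$. Evaluate $(u,v)$ at an independent uniform time in $[0,2y^2]$. This is a coupling with $\E\mathcal Q\le nc/y^2$, and \eqref{eq:diss} finishes the proof. \qed

\section{Gaussian perturbations: Proof of Lemma \ref{lem:gauss}}\label{sec:gauss}

Rescale so that $y_m=1$, and drop the index $m$. Let $\mathcal S$ be the support of $\chi$. Put $L=\lceil T^{1/4}\rceil$ and $\eps=T^{-1/20}$. Split the gap indices into consecutive blocks $B$ of length $L$, discarding a remainder of fewer than $L$ indices. Let $B^\circ$ be $B$ without its last $k-1$ indices.

Call $B$ \emph{relevant} if the union of its closed gaps meets $\mathcal S$. Other blocks contribute nothing to $Z$ or $Z'$. Call a relevant block \emph{regular} if $U_B\le T^{-1/2}$ and all its gaps exceed $\frac12T^{-3}$.

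\paragraph{Step 1: Few relevant blocks are long.}
A relevant block with $U_B>T^{-1/2}$ covers a length of at least $T^{-1/2}$ in the $1$-neighbourhood of $\mathcal S$. By \eqref{eq:supp} and (R5), there are at most $CnT^{-1/2}$ such blocks. They contain at most $CnT^{-1/4}$ indices.

\paragraph{Step 2: Few relevant gaps are tiny.}
Make a second partition into blocks $B'$ of length $L'=\lceil40T\rceil$, again discarding a remainder, which has at most $n/T$ indices. By \eqref{eq:supp}, at most $40T$ eigenvalues lie within distance $2$ of any point of $\mathcal S$. So if $\lambda_i$ is within distance $1$ of $\mathcal S$ and $i\in B'$, then $U_{B'}\ge1$.

Apply Lemma \ref{lem:couple} with $c=T^{-2}$. By Lemma \ref{lem:circ}, $\PP(V_{B'}>2cL')\le2/L'$. If $U_{B'}\ge1$ and $V_{B'}\le2cL'$, then $W_{B'}^+\ge\frac12\ge V_{B'}$. Summing over these blocks,
\[
\E\sum_{B'}W^-_{B'}/c\le8nc^2L'^2\le Cn/T^2 .
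\]
If $u_i\le\frac12T^{-3}$, then either $\xi_i\le1/T$ or $(v_i-u_i)/c\ge1/(2T)$. The first alternative has probability at most $1/T$. So the expected number of indices with $u_i\le\frac12T^{-3}$ and $\mathrm{dist}(\lambda_i,\mathcal S)\le1$ is at most $Cn/T$. With Step 1, the relevant blocks that are not regular contain at most $CnT^{-1/4}$ indices in expectation.

\paragraph{Step 3: Reduction to block sums.}
Let $B$ be regular and $i\in B^\circ$. The factor $\zeta$ in $w_i$ equals $1$. Since $\chi$ is $C$-Lipschitz, both $w_i$ and $\chi(\lambda_i)$ are within $CT^{-1/2}$ of a number in $[0,1]$ that depends only on $B$. Hence $\E|Z'|\le CnT^{-1/4}$, and
\begin{equation}\label{eq:blocks}
\E|Z|\le CnT^{-1/4}+\E\sum_{B\text{ regular}}|Y_B|,\qquad Y_B=\sum_{i\in B^\circ}s_i(f_i-\mu).
\end{equation}

\paragraph{Step 4: Matching a block with the circular ensemble.}
For $c\in(1+\eps)^{\mathbb Z}$, call $B$ \emph{$c$-matched} if $(1+\eps)cL\le U_B<(1+\eps)^2cL$. Each block is matched for exactly one $c$. For a regular block this $c$ lies in $[\frac18T^{-3},T^{-1/2}/L]$, a range that contains at most $C\eps^{-1}\log T$ values.

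Fix such a $c$. The sum of $|Y_B|$ over $c$-matched blocks depends only on $u$, so we may compute its mean under the coupling of Lemma \ref{lem:couple} for this $c$. Call $B$ \emph{typical} if
\[
\Big|\sum_{j\in B}\xi_j-L\Big|\le\frac{\eps L}2,\qquad
\#\{j\in B:\xi_j\le\sqrt\eps\}\le4\sqrt\eps L,\qquad
|Y_B(\xi)|\le\sqrt\eps L,
\]
where $Y_B(\xi)$ is $Y_B$ evaluated on the gaps $\xi$. For the middle condition, bound the indicator by $\min\{1,(1-\log(\xi_j/\sqrt\eps))_+\}$. This has mean at most $e\sqrt\eps$ and is $1$-Lipschitz in $\log\xi_j$. By Lemma \ref{lem:circ}, the three resulting sums have variance at most $CL$. So $B$ fails to be typical with probability at most $C/(\eps^2L)$.

On a $c$-matched typical block, $W_B^+\ge U_B-V_B\ge\eps cL/2$ and $V_B\le(1+\eps/2)cL$. The term of $B$ in Lemma \ref{lem:couple} is then at least $\eps W_B^-/(16c^2L^2)$. Summing over these blocks,
\begin{equation}\label{eq:Wminus}
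\E\sum_BW_B^-/c\le16nc^2L^2/\eps\le16n/(\eps T).
\end{equation}
On the same blocks,
\[
\sum_{j\in B}|u_j-v_j|=U_B-V_B+2W_B^-\le4\eps cL+2W_B^- .
\]
Since $f$ is scale-invariant, bounded, and Lipschitz in logarithmic coordinates,
\[
|Y_B-Y_B(\xi)|\le C\sum_{j\in B}\min\Big(1,\Big|\log\frac{u_j}{v_j}\Big|\Big)\le C\sum_{j\in B}\Big(\frac{|u_j-v_j|}{c\sqrt\eps}+\mathbf 1\{\xi_j\le\sqrt\eps\}\Big).
\]
Thus $|Y_B|\le C\sqrt\eps L+CW_B^-/(c\sqrt\eps)$. On atypical blocks we use $|Y_B|\le L$. With \eqref{eq:Wminus},
\[
\E\sum_{B\ c\text{-matched}}|Y_B|\le C\sqrt\eps\,L\,\E\#\{B\ c\text{-matched}\}+\frac{Cn}{\eps^{3/2}T}+\frac{Cn}{\eps^2L}.
\]
Summed over $c$, the first term is at most $Cn\sqrt\eps=CnT^{-1/40}$. The other two total at most $CnT^{-1/10}\log T$. Inserting this in \eqref{eq:blocks} proves the lemma. \qed

\section{Weak delocalization: Proof of Lemma \ref{lem:deloc}}

Denote the matrix by $H$, and put $\beta=\Lambda^{-1/4}$. Take a net of $J$ with spacing $y_{m_+}/2$.

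\paragraph{Step 1: A small-ball estimate.}
Fix $E$ in the net, $m_-<l\le m_+$, and an index $a$. Write $y=y_l$. Let $R^{(a)}$ be the resolvent at $E+\ii y$ of the minor that omits $a$, and let $h$ be the $a$th column of $H$ without its diagonal entry. The matrix $A=\im R^{(a)}$ is real, positive semidefinite, independent of $h$, and has norm at most $1/y$. Put
\[
S=\{b\ne a:A_{bb}\le1\},\qquad\tau=\frac{T_l}{8y}\ge\frac T{8y_0},\qquad\kappa=\frac{2400\log n}{p\tau}.
\]
Since $p\tau\ge\Lambda/(8T)$, we have $\kappa\le\beta$. Also $p\kappa/(3y)=6400\log n/T_l\le1$.

Condition on a minor with $\sum_{b\in S}A_{bb}\ge\tau$, and let $Y$ be an independent centred Gaussian vector with covariance $2\kappa A$. By \eqref{eq:char},
\begin{align*}
\E e^{-\kappa h^\top Ah}=\E e^{\ii\langle Y,h\rangle}
&\le\PP\Big(\max_{b\in S}|Y_b|>1\Big)+\E e^{-p\sum_{b\in S}Y_b^2/12}\\
&\le2ne^{-1/(4\kappa)}+\det\Big(I+\frac{p\kappa}3A_{SS}\Big)^{-1/2}.
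\end{align*}
The first term is at most $n^{-200}$. Since $\log(1+x)\ge x/2$ on $[0,1]$, the second is at most $e^{-p\kappa\tau/12}=n^{-200}$. Hence $h^\top Ah\ge1/\kappa$ except with probability $6n^{-200}$. In that case the Schur complement formula gives $|R_{aa}|\le1/(h^\top Ah)\le\beta$.

There are at most $n^5$ triples $(E,l,a)$. So with probability at least $1-n^{-100}$, for all of them,
\begin{equation}\label{eq:imp}
\sum_{b\in S}A_{bb}\ge\tau\quad\Longrightarrow\quad|R_{aa}(E+\ii y_l)|\le\beta .
\end{equation}

\paragraph{Step 2: Induction over scales.}
Work on this event. Let $E$ be a net point with $N_E(y_l)\ge T_l/4$ for $m_-\le l\le m$. We claim that $\max_a\im R_{aa}(E+\ii y_l)\le\beta$ for these $l$. At $l=m_-$ this follows from $1/y_{m_-}\le\beta$.

Assume the claim at $l-1$, and work at $E+\ii y_l$. By (R1), $\im R_{bb}\le2\beta\le\frac12$ for all $b$. Fix $a$ and set $A_{aa}=0$. The identity $R_{bb}-R^{(a)}_{bb}=R_{ab}^2/R_{aa}$ and the Ward identity give
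\[
\sum_b|\im R_{bb}-A_{bb}|\le\frac{\sum_b|R_{ab}|^2}{|R_{aa}|}=\frac{\im R_{aa}}{y_l|R_{aa}|}\le\frac1{y_l}.
\]
For $b\notin S$ we have $\im R_{bb}\le|\im R_{bb}-A_{bb}|$. Therefore
\[
\sum_{b\in S}A_{bb}\ge\im\tr R-\frac1{y_l}=\frac{N_E(y_l)-1}{y_l}\ge\tau .
\]
Now \eqref{eq:imp} proves the claim at $l$.

Summing over $l\le m$, with the bound $1/y_l$ for $l<m_-$, gives $\gamma_a(E,y_m)\le C\beta\log n$. By (R2), passing from a point of $J$ to the nearest net point changes $N_E(y_l)$ and $\gamma_a$ by a factor less than $2$. Since $2C\beta\log n\le\Lambda^{-1/5}$, the lemma follows. \qed

\section{Removing the Gaussian component: Proof of Lemma \ref{lem:comp}}\label{sec:comp}

Fix $m$, write $y=y_m$, and drop the index $m$. Put $\eta=yT^{-10}$ and $\theta=yT^{-3}$. The symbol $T^{O(1)}$ means $C$ times a power of $T$ whose exponent is absolute and does not depend on $D$.

\paragraph{Step 1: Smoothing.}
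We first approximate sums of the form $\sum_iw_i\,g_i(u_i,\dots,u_{i+k-1})$, where $g_i=s_i(f-\mu)$ or $g_i=1$. Let $F_i(u)=g_i(u)\zeta(u)/u_1$, extended by zero to $\R^k$. Its derivatives of order $j\le3$ are bounded by $C\theta^{-1-j}$. Let $\iota(E)=\#\{j:\lambda_j>E\}$, the index of the gap that contains $E$. The sum equals $\int\chi(E)\Psi_0(E)\,dE$, where
\[
\Psi_0(E)=F_{\iota(E)}(u_{\iota(E)},\dots,u_{\iota(E)+k-1})\quad\text{if }1\le\iota(E)\le n-k,
\]
and $\Psi_0(E)=0$ otherwise.

Fix a smooth $\omega:\R\to[0,1]$ that equals $1$ on $[-\frac14,\frac14]$ and is supported in $(-\frac12,\frac12)$. Define
\begin{gather*}
\mathcal N(E)=n+\frac1\pi\im\tr\log(H-E-\ii\eta),\qquad
\tilde u_j(E)=\int_{E-y}^{E+y}\omega(\mathcal N(E')-j)\,dE',\\
\Psi(E)=\sum_{i=1}^{n-k}\omega(\mathcal N(E)-i)\,F_i\big(\tilde u_i(E),\dots,\tilde u_{i+k-1}(E)\big).
\end{gather*}
At most one term of the last sum is nonzero.

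Call $E'$ \emph{bad} if $|\mathcal N(E')-\iota(E')|>\frac14$. We have $|\mathcal N(E')-\iota(E')|\le\sum_j\min(1,\eta/|\lambda_j-E'|)$. Let $E$ be in the support of $\chi$. By (R3) and \eqref{eq:supp}, the bad points of $[E-y,E+y]$ have measure at most
\[
C\eta\log T\sum_j\frac y{|\lambda_j-E|+y}\le C\eta T^2\log T=:\Delta .
\]
So $\tilde u_j(E)$ is within $\Delta$ of the length $\hat u_j$ of the part of the $j$th gap that lies in $[E-y,E+y]$.

For $i=\iota(E)\in[1,n-k]$ we have $F_i(\hat u_i,\dots,\hat u_{i+k-1})=\Psi_0(E)$. Indeed, if one of these $k$ gaps leaves the window, then some $\hat u_j\ge y/k$ and both sides vanish. Hence $|\Psi(E)-\Psi_0(E)|\le C\theta^{-2}\Delta$ unless $E$ is bad, and it is always at most $C/\theta$. By (R5),
\[
\int\chi\,|\Psi-\Psi_0|\,dE\le\frac{Cn}T\Big(\frac{y\Delta}{\theta^2}+\frac\Delta\theta\Big)\le\frac{Cn}T .
\]
Since $\chi$ is bounded and $(C/y)$-Lipschitz, we also have
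\[
\Big|\sum_i\chi(\lambda_i)-\frac1\pi\int\chi(E)\im\tr R(E+\ii\eta)\,dE\Big|\le Cn\,\frac\eta y\log\frac y\eta\le\frac{Cn}T .
\]

Thus, for every matrix, each of $Z_m$ and $Z_m'$ is within $Cn/T$ of a smooth function $\tilde Z=\int\chi(E)\tilde\Psi(E)\,dE$. Here $\tilde\Psi(E)$ is $\Psi(E)$ or $\frac1\pi\im\tr R(E+\ii\eta)-\Psi(E)$, respectively. Put
\[
\Theta=\big((\tilde Z/n)^2+T^{-2}\big)^{1/2}.
\]
It suffices to construct $X$ with $|\E\Theta(H)-\E\Theta(X+yG)|\le C/T$.

\paragraph{Step 2: Derivatives in one entry.}
Let $\mathcal G$ be the set of $E\in J$ with $\Gamma_E(y)\le3T^2$ and $N_E(y_l)\ge T_l/2$ for all $m_-\le l\le m$. By (R5), the measure $\varpi(dE)=\mathbf 1_{\mathcal G}\,dE/(ny)$ has mass at most $1$. Write $\gamma_a=\gamma_a(E,y)$, and let $H^h$ be $H$ with $h$ added to $H_{ab}=H_{ba}$.

Suppose that $H$ satisfies the conclusion of Lemma \ref{lem:deloc}, so that $\gamma_a\le\Lambda^{-1/5}$ on $\mathcal G$. We claim that, for $j\le3$,
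\begin{equation}\label{eq:der}
\sup_{|h|\le1}|\partial_h^j\Theta(H^h)|\le T^{O(1)}\int(\gamma_a\gamma_b)^{j/2}\,\varpi(dE),\qquad j\ge1,
\end{equation}
where the right side is evaluated at $H$.

By (R4) and \eqref{eq:supp}, the integrand $\chi\tilde\Psi$ for $H^h$ vanishes for all $h$ unless $E\in\mathcal G$. Fix $E\in\mathcal G$. The integrand is built from $\tr\log(H^h-z)$ and its $z$-derivative, evaluated at points
\[
z_0=E'+\ii\eta\quad(|E'-E|\le y)\qquad\text{or}\qquad z_0=E+\ii y_l\quad(l\le m+1).
\]
If $|z-z_0|\le\frac12\im z_0$, then $|\lambda-z|\ge(|\lambda-E|+y)/(CT^{10})$ for all real $\lambda$. So (R3) and the Cauchy--Schwarz inequality give $|R_{ab}(z)|\le CT^{10}\sqrt{\gamma_a\gamma_b}$, and likewise for $R_{aa}$ and $R_{bb}$. Now
\[
\frac{\det(H^h-z)}{\det(H-z)}=(1+hR_{ab})^2-h^2R_{aa}R_{bb}\qquad(a\ne b),
\]
and the ratio is $1+hR_{aa}$ when $a=b$. It is within $\frac12$ of $1$ for complex $|h|\le r:=(C'T^{10}\sqrt{\gamma_a\gamma_b})^{-1}$, where $C'$ is a large constant. For $D$ large, $r\ge2$.

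Apply Cauchy's estimates to the logarithm of this ratio, in $h$ and $z$. For $|h|\le1$ and $1\le j\le3$, the $j$th derivatives in $h$ of
\[
\mathcal N(E'),\qquad\tilde u_i(E)/y,\qquad\eta\im\tr R(E+\ii\eta),\qquad N_E(y_l),\qquad\Gamma_E(y)
\]
are at most $Cr^{-j}$. On the support of $\chi$ we also have $\im\tr R(E+\ii\eta)\le8T/\eta$, and $\chi$ has at most $C\log n\le CT$ factors. The chain rule gives
\[
|\partial_h^j(\chi\tilde\Psi)|\le T^{O(1)}y^{-1}(\gamma_a\gamma_b)^{j/2}.
\]
Integrate over $E$. The first three derivatives of $x\mapsto(x^2+T^{-2})^{1/2}$ are at most $CT^2$. So the chain rule and H\"older's inequality for $\varpi$ give \eqref{eq:der}.

For an arbitrary matrix, the same argument at $h=0$, with $\gamma_a\le2/y\le2n^2$, bounds these derivatives by $Cn^{10}$.

\paragraph{Step 3: The interpolation.}
For a pair $e=(a,b)$ with $a<b$, let $\nu_e$ be the law of $H_{ab}$. Let $\nu_e^0$ be that law conditioned on $I_e$, with mean $x_e$ and variance $p_e\ge p$. For $t\in[0,1]$ put
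\[
\nu_{e,t}=\nu_e+\frac{ty^2}{p_e}\big(\delta_{x_e}-\nu_e^0\big).
\]
Since $y^2/p\le T^4/\Lambda^2\le\frac14$ and $\nu_e\ge\frac12\nu_e^0$, this is a probability measure that dominates $\frac14\nu_e^0$. It gives mass at most $1/\Lambda$ to the complement of $I_e$.

Let $X_t$ have independent entries, with laws $\nu_{e,t}$ off the diagonal and the laws of $H_{aa}$ on it. Put $H_t=X_t+y\sqrt t\,G$ and $X=X_1$. Then $H_0$ has the law of $H$, and every $H_t$ satisfies \eqref{eq:char}.

Let $\Phi_e(x)$ be the mean of $\Theta(H_t)$ when the entry $e$ of $X_t$ is set to $x$. Taylor's formula gives a probability measure $\hat\nu_e$ on $I_e$ such that
\[
\int\Phi_e\,d\nu_e^0-\Phi_e(x_e)=\frac{p_e}2\int\Phi_e''\,d\hat\nu_e .
\]
Together with Gaussian integration by parts, this yields
\[
\frac d{dt}\E\Theta(H_t)=\frac{y^2}2\sum_e\int\Phi_e''\,d(\nu_{e,t}-\hat\nu_e)+y^2\sum_a\E\,\partial_{aa}^2\Theta(H_t).
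\]
Let $\tau_e$ be the indicator that the entry $e$ of $X_t$ is outside $I_e$. Then
\[
\Big|\int\Phi_e''\,d(\nu_{e,t}-\hat\nu_e)\Big|\le\sup_{I_e}|\Phi_e'''|+\frac1\Lambda\sup_{I_e}|\Phi_e''|+\E\big[\tau_e\,|\partial_e^2\Theta(H_t)|\big].
\]
The event $\tau_e=0$ has probability at least $\frac12$ and is independent of the other entries and of $G$. Hence
\[
\sup_{I_e}|\Phi_e^{(j)}|\le2\,\E\sup_{|h|\le1}|\partial_h^j\Theta(H_t^h)| .
\]
Use \eqref{eq:der} on the event of Lemma \ref{lem:deloc} for $H_t$, and the bound $Cn^{10}$ off it. We obtain
\begin{equation}\label{eq:flow}
\Big|\frac d{dt}\E\Theta(H_t)\Big|\le T^{O(1)}\,\E\sup_\gamma\,y^2\Big(\sum_{a<b}\gamma_a\gamma_b\Big(\sqrt{\gamma_a\gamma_b}+\frac1\Lambda+\tau_{ab}\Big)+\sum_a\gamma_a^2\Big)+Cn^{-50}.
\end{equation}
The supremum is over vectors with $0\le\gamma_a\le\Lambda^{-1/5}$ and $\sum_a\gamma_a\le\ell:=\lceil3T^2/y\rceil$.

\paragraph{Step 4: Bounding the error terms.}
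Note that $y\ell\le4T^2$ and $y\le T^2/\Lambda$. So the terms of \eqref{eq:flow} that do not involve $\tau_{ab}$ total at most $T^{O(1)}\Lambda^{-1/5}$.

For the remaining term, the polytope $\{0\le\gamma_a\le1,\ \sum_a\gamma_a\le\ell\}$ has vertices with entries in $\{0,1\}$. By bilinearity,
\[
\sup_\gamma\sum_{a<b}\gamma_a\gamma_b\tau_{ab}\le\max_{|S|,|S'|\le\ell}\ \sum_{a\in S,\ b\in S',\ a<b}\tau_{ab}.
\]
Each sum on the right has independent Bernoulli terms and mean at most $\ell^2/\Lambda$. By Chernoff's bound, it exceeds any $x\ge6\ell^2/\Lambda$ with probability at most $2^{-x}$. There are at most $(n+1)^{2\ell}$ pairs $(S,S')$. So the expected maximum is at most $C(\ell^2/\Lambda+\ell\log n)$, and this term contributes at most $T^{O(1)}/\Lambda$.

The right side of \eqref{eq:flow} is therefore at most $T^{O(1)}\Lambda^{-1/5}=T^{O(1)}T^{-D/5}$. We now fix $D$ large enough that this is at most $C/T$ and that the earlier requirements on $D$ hold. Integrating over $t\in[0,1]$ proves the lemma. \qed

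\section{Conclusion and future work}

For real symmetric matrices with independent entries, GOE gap statistics follow from one inequality between the noise and the mean spacing. The argument uses the monotonicity of gaps in place of a local law, which is why the unperturbed matrix may be arbitrary.

Three questions remain open. Our power of $\log n$ is large and not optimized; it would be interesting to know whether $\Lambda\to\infty$ suffices. It would also be valuable to find conditions, at this level of generality, under which the conclusion holds at every bulk index. Finally, independence is used only in Sections 9 and 10, and one may ask whether it can be relaxed to cover exponential random graphs.

\end{document}
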